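# The unavoidable minors of cosimple matroids of large girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davies, Hatzel, Knauer, McCarty and Ueckerdt proved that every cosimple GF(q)-representable matroid of sufficiently large girth has an $M(K_t)$- or $M(K_t)^*$-minor. We remove the representability hypothesis: every cosimple matroid of sufficiently large girth has a $U_{t,t+2}$-, $M(K_t)$-, $M(K_t)^*$- or $B(K_t)$-minor. This proves the strongest of their conjectures. We deduce it from the inequality $\operatorname{girth}(M)\,r^*(M)\le c|E(M)|$, which holds whenever a uniform, a graphic and a bicircular matroid are excluded as minors. We also prove the linear case of Geelen's Growth Rate Conjecture, and a conjecture of Geelen, Gerards and Whittle on highly vertically connected matroids.

## 1. Introduction

Matroids are finite, and our notation follows Oxley [12]. The *girth* of a matroid is the size of a smallest circuit. We write $r^*(M)=|E(M)|-r(M)$, and $B(G)$ for the bicircular matroid of a graph $G$. For $a\ge1$, let $\tau_a(M)$ be the least number of sets of rank at most $a$ whose union is $E(M)$.

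### Previous results

Generalizing theorems of Mader [9] and Thomassen [13] on graphs, Davies, Hatzel, Knauer, McCarty and Ueckerdt proved the following conjecture of Geelen, Gerards and Whittle [3].

> **Theorem** ([1, Theorem 1]). For every finite field GF(q) and every $t$, each cosimple GF(q)-representable matroid of sufficiently large girth has an $M(K_t)$- or $M(K_t)^*$-minor.

They also show that, when these two minors are absent, a short circuit can be found with at most two elements outside any prescribed basis [1, Theorem 4]. Their proof encodes a representation as a set system, and it needs the field to be finite.

To my knowledge, this is the strongest previous result on the problem. The authors conjectured an extension to matroids with no $U_{2,t+2}$- or $U_{t,t+2}$-minor [1, Conjecture 6], and an extension to all matroids [1, Conjecture 8].

### New results

Our main theorem is Conjecture 8 of [1].

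**Theorem A.** *For every positive integer $t$ there is an integer $g(t)$ such that every nonempty cosimple matroid of girth at least $g(t)$ has a minor isomorphic to $U_{t,t+2}$, $M(K_t)$, $M(K_t)^*$ or $B(K_t)$.*

The graph with two vertices and $m$ parallel edges is a minor of $K_{m+1}$, so $B(K_{m+1})$ has a $U_{2,m}$-minor. Hence Theorem A implies Conjecture 6 of [1]. It also implies the theorem quoted above, since neither $U_{t,t+2}$ nor $B(K_t)$ is GF(q)-representable when $t\ge q+3$.

As observed in [1], each of the four families has cosimple minors of arbitrarily large girth. So Theorem A determines exactly which minor-closed classes contain cosimple matroids of arbitrarily large girth. This gives the finite characterization sought in [1, Conjecture 7].

We derive Theorem A from a statement that needs neither cosimplicity nor an excluded cographic minor.

**Theorem B.** *For all integers $1\le a<b$ and $t\ge1$ there is a constant $c$ with the following property. Let $M$ have no $U_{a+1,b}$-, $M(K_t)$- or $B(K_t)$-minor, and suppose $r^*(M)>0$. Then for every basis $B$ of $M$ there is a circuit $C$ with*
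$$|C\setminus B|\le a+1\qquad\text{and}\qquad |C\cap B|\le c\,\frac{r(M)}{r^*(M)}.$$
*In particular, taking $c\ge a+1$,*
$$\operatorname{girth}(M)\cdot r^*(M)\le c\,|E(M)|.\tag{1}$$

For GF(q)-representable matroids and $a=1$, this is implicit in the proof in [1].

Theorem B characterizes the minor-closed classes that satisfy an inequality of the form (1). Indeed, the matroids $U_{t,2t}$ have unbounded girth and corank at least a third of their size. So do $M(G)$ and $B(G)$ for cubic graphs $G$ of large girth.

The main ingredient is a density theorem.

**Theorem C.** *For all integers $1\le a<b$ and $t\ge1$ there is a constant $\alpha\ge 1$ such that every matroid $M$ of positive rank with no $U_{a+1,b}$-, $M(K_t)$- or $B(K_t)$-minor satisfies $\tau_a(M)\le\alpha\,r(M)$.*

This is the linear case of Geelen's Growth Rate Conjecture ([2]; see [5, Conjecture 1.2]). The case $a=1$ is due to Geelen and Whittle [7]. For general $a$, the best previous bound I know of is polynomial in $r(M)$, due to Geelen and Nelson [5].

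A matroid $M$ is *vertically $k$-connected* if, for every partition $(P,Q)$ of $E(M)$ with $r(P)+r(Q)-r(M)<k-1$, one of $P,Q$ is spanning. Theorems B and C together give the following.

**Theorem D.** *For every $t\ge2$ there is an integer $k$ with the following property. If $r(M)>0$ and neither $M$ nor $M^*$ has a $U_{t,2t}$-, $M(K_t)$- or $B(K_t)$-minor, then $M$ has a cocircuit of rank less than $k$. Consequently, if $M$ is vertically $k$-connected and $r(M)\ge k$, then $M$ or $M^*$ has one of these three minors.*

The last assertion was conjectured by Geelen, Gerards and Whittle [3]; see also [6, Section 1]. The wording in [6] asks for many elements rather than large rank. Some rank condition is necessary, since every rank-one matroid satisfies the definition above.

Our constants are very large. We claim no quantitative improvement over [1] for a fixed finite field.

### Results used

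A matroid is *round* if it has no two disjoint cocircuits. Equivalently, every partition of its ground set into two parts has a spanning part. Let $\omega(M)$ be the largest rank of a round minor of $M$. We use three published results.

**(F1)** (Geelen and Kabell [4, Theorem 1.1], for two cocircuits.) For all $b,t$ there is an $n$ such that every matroid $M$ with no $U_{b,2b}$-, $M(K_t)$- or $B(K_t)$-minor has $\omega(M)\le n$.

**(F2)** (Geelen and Kabell [4]; see [5, Theorem 2.1].) If $1\le a<b$, $M$ has no $U_{a+1,b}$-minor, and $r(M)>a$, then $\tau_a(M)\le\binom{b-1}{a}^{r(M)-a}$.

**(F3)** (Geelen and Whittle [7].) For every $t$ there is an $\ell$ such that every simple matroid $M$ with no $U_{2,t+2}$- or $M(K_t)$-minor has $|E(M)|\le\ell\,r(M)$.

### Method and credit

Geelen and Whittle [7] count round flats of each rank in an extremal minor, in the spirit of Mader's argument. We replace round flats by *tied sets*, whose roundness may be certified by elements outside the set. We measure these sets with the weighted covers of Geelen and Nelson [5]. The resulting potential behaves well under contraction, and a sampling argument shows that it is linear in the rank (Sections 2 and 3).

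In Section 4 we contract a random part of a basis and double count. This is modelled on Chazelle's proof of Haussler's packing lemma [8] (see [10]). The relevance of that lemma to girth was discovered in [1], and the final application of (F3) to the dual is also taken from [1].

## 2. Tied sets

We write $X+e$ for $X\cup\{e\}$ and $X-e$ for $X\setminus\{e\}$. The parts of a partition may be empty.

In Sections 2–4 we keep contracted elements as loops. Thus $M/X$ has ground set $E(M)$, and $\operatorname{cl}_{M/X}(A)=\operatorname{cl}_M(A\cup X)$. Adding loops does not change $\omega$.

**Definition.** A set $W$ *ties* a set $G$ in $M$ if, for every partition $(P,Q)$ of $W$, either $G\subseteq\operatorname{cl}(P)$ or $G\subseteq\operatorname{cl}(Q)$. The set $G$ is *$s$-tied* if some set of rank at most $s$ ties it.

Every singleton is 1-tied.

**Lemma 2.1.** *Suppose $W$ ties $G$ in $M$.*

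(a) *Every superset of $W$ ties every subset of $\operatorname{cl}(G)$. Also, $W$ ties $G$ in $M/X$ for every $X$.*

(b) *We have $r(G)\le\omega(M)$.*

(c) *Suppose $W'$ ties $R$, and $G\subseteq\operatorname{cl}(R+e)$ but $G\not\subseteq\operatorname{cl}(R)$. Then $(W\cup W')+e$ ties $G+e$.*

*Proof.* Part (a) is immediate from the definition.

For (b), extend a basis $I$ of $G$ to a basis $I\cup X$ of $M$, with $I\cap X=\emptyset$. The matroid $M/X$ has rank $r(G)$ and is spanned by $G$. By (a), its ground set ties $G$. So $M/X$ is round.

For (c), the exchange property gives $e\in\operatorname{cl}(R\cup G)$. Let $(P,Q)$ be a partition of $(W\cup W')+e$. By symmetry, assume $R\subseteq\operatorname{cl}(P)$. If $e\in P$ or $G\subseteq\operatorname{cl}(P)$, then $G+e\subseteq\operatorname{cl}(P)$. Otherwise $e\in Q$ and $G\subseteq\operatorname{cl}(Q)$. ∎

A *cover* of a family $\mathcal A$ of sets is a family $\mathcal F$ of flats such that every member of $\mathcal A$ lies in a member of $\mathcal F$. Its *weight* is $\sum_{F\in\mathcal F}4^{r(F)}$. Let $w_M(\mathcal A)$ be the least weight of a cover of $\mathcal A$, and call a cover of this weight *optimal*.

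**Lemma 2.2.** *Let $\omega(M)\le n$, let $F$ be a flat, and let $\mathcal A$ be a family of $s$-tied subsets of $F$. Then $\mathcal A$ has a cover $\mathcal H$ such that*
$$\sum_{H\in\mathcal H}2^{r(H)}\le2^{r(F)},$$
*and each $H\in\mathcal H$ lies in $F$, contains a member of $\mathcal A$, and is $4^ns$-tied.*

*Proof.* We use induction on $r(F)$. If $\mathcal A$ is empty, take $\mathcal H=\emptyset$. Suppose there are flats $F_1,F_2\subsetneq F$ such that every member of $\mathcal A$ lies in one of them. Apply induction to each $F_i$ and the members it contains, and take the union of the two covers.

Now assume that $\mathcal A$ is nonempty and that no such $F_1,F_2$ exist. We show that $\mathcal H=\{F\}$ works.

We claim that for all flats $P,Q\subseteq F$ there is a subfamily $\mathcal B(P,Q)\subseteq\mathcal A$, of size at most $2^{2r(F)-r(P)-r(Q)}-1$, with this property:

> If $P'\supseteq P$ and $Q'\supseteq Q$ are flats, and each member of $\mathcal B(P,Q)$ lies in $P'$ or in $Q'$, then $F$ lies in $P'$ or in $Q'$.

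We prove the claim by induction on $2r(F)-r(P)-r(Q)$. If $P=F$ or $Q=F$, take the empty family. Otherwise some $G\in\mathcal A$ lies in neither $P$ nor $Q$. Then
$$\mathcal B(P,Q)=\{G\}\cup\mathcal B(\operatorname{cl}(P\cup G),Q)\cup\mathcal B(P,\operatorname{cl}(Q\cup G))$$
has the required size and property.

For each member of $\mathcal B(\operatorname{cl}(\emptyset),\operatorname{cl}(\emptyset))$, choose a set of rank at most $s$ that ties it. Let $W$ be the union of these sets, so $r(W)\le4^{r(F)}s$. Given a partition $(W_1,W_2)$ of $W$, apply the property with $P'=\operatorname{cl}(W_1)$ and $Q'=\operatorname{cl}(W_2)$. This shows that $W$ ties $F$. By Lemma 2.1(b) we have $r(F)\le n$, so $F$ is $4^ns$-tied. ∎

**Lemma 2.3.** *If $\omega(M)\le n$, then every flat in an optimal cover of a family of $s$-tied sets has rank at most $n$.*

*Proof.* Suppose a flat $F$ of the cover has rank greater than $n$. Apply Lemma 2.2 to the members of the family that lie in $F$. The resulting flats have rank at most $n$, so their total weight is at most $2^n2^{r(F)}<4^{r(F)}$. Replacing $F$ by these flats contradicts optimality. ∎

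## 3. A linear bound

Fix $n\ge2$. **Every matroid in this section, up to and including Corollary 3.3, satisfies $\omega\le n$.** Put $s_k=4^{(n+1)(k-1)}$, so that
$$s_1=1,\qquad s_2\ge n+1,\qquad s_{k+1}\ge4^ns_k+s_k+1.$$
Let $\mathcal A_k(M)$ be the family of $s_k$-tied sets of rank exactly $k$. By Lemma 2.1(b), $\mathcal A_{n+1}(M)$ is empty. Define
$$\Phi(M)=\sum_{k=1}^n w_M(\mathcal A_k(M)).$$
For a nonloop $e$, define
$$\mathcal A_k^e(M)=\{G\in\mathcal A_k(M):G+e\text{ is }s_{k+1}\text{-tied}\},\qquad \delta_M(e)=\sum_{k=1}^n w_M(\mathcal A_k^e(M)).$$

**Lemma 3.1.** *For every nonloop $e$ of $M$, we have $\Phi(M)\le\Phi(M/e)+\delta_M(e)$.*

*Proof.* Fix $k$ and let $\mathcal B=\mathcal A_k(M)\setminus\mathcal A_k^e(M)$. It suffices to prove
$$w_M(\mathcal B)\le w_{M/e}(\mathcal A_k(M/e)).$$
By Lemma 2.1(a), no member of $\mathcal B$ spans $e$, and therefore $\mathcal B\subseteq\mathcal A_k(M/e)$.

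Let $F$ belong to an optimal cover of $\mathcal A_k(M/e)$ in $M/e$, and let $j=r_{M/e}(F)$. Then $F$ is a flat of $M$ of rank $j+1$ containing $e$. It suffices to show that the family $\mathcal B_F=\{G\in\mathcal B:G\subseteq F\}$ has a cover in $M$ of weight at most $4^j$.

Apply Lemma 2.2 in $M$ to $F$ and $\mathcal B_F$, obtaining $\mathcal H$. Each $H\in\mathcal H$ is $4^ns_k$-tied and contains some $G\in\mathcal B$. Since $G+e$ is not $s_{k+1}$-tied, we have $e\notin H$. Thus $r_M(H)\le j$.

Suppose some $H\in\mathcal H$ has rank $j$. Then $F=\operatorname{cl}_M(H+e)$. If some $G\in\mathcal B_F$ were not contained in $H$, Lemma 2.1(c) would show that $G+e$ is $(s_k+4^ns_k+1)$-tied, contrary to $G\in\mathcal B$. So $\{H\}$ covers $\mathcal B_F$, and its weight is $4^j$.

Otherwise every $H\in\mathcal H$ has rank at most $j-1$, and
$$\sum_{H\in\mathcal H}4^{r_M(H)}\le2^{j-1}\sum_{H\in\mathcal H}2^{r_M(H)}\le2^{j-1}2^{j+1}=4^j.\qquad∎$$

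**Proposition 3.2.** *There is a constant $\kappa=\kappa(n)\ge1$ such that $\Phi(M)\le\kappa\,r(M)$.*

*Proof.* Put
$$s=s_{n+1},\qquad\lambda=8n^2s,\qquad h=\lambda^s,\qquad\kappa=n\,4^{1+sh}.$$
A matroid of rank zero has $\Phi=0$, so assume $r(M)>0$. Among the contractions $N=M/X$ of positive rank, choose one maximizing $\rho=\Phi(N)/r(N)$. Suppose for a contradiction that $\rho>\kappa$.

We work in $N$, and write $r=r(N)$. For every nonloop $e$, the choice of $N$ gives $\Phi(N/e)\le\rho(r-1)$. So Lemma 3.1 gives
$$\delta_N(e)\ge\rho.\tag{2}$$
We will use (2) to show that random flats of bounded rank span $N$ impossibly quickly.

**Claim 1.** *There is a random flat $\mathbf F$, always of rank at most $n$, such that $\Pr(e\in\mathbf F)\ge1/(2r)$ for every nonloop $e$.*

Let $\mathcal F_k$ be an optimal cover of $\mathcal A_k(N)$, so $\mathcal F_{n+1}=\emptyset$. Choose a pair $(k,F)$ with $k\le n$ and $F\in\mathcal F_k$, with probability $4^{r(F)}/\Phi(N)$, and let $\mathbf F=F$. The rank bound follows from Lemma 2.3.

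Let $G\in\mathcal A_k^e(N)$. Then $G+e$ belongs to $\mathcal A_k(N)$ if $G$ spans $e$, and to $\mathcal A_{k+1}(N)$ otherwise. So the members of $\mathcal F_k\cup\mathcal F_{k+1}$ that contain $e$ cover $\mathcal A_k^e(N)$. Summing over $k$ and using (2), we get
$$\rho\le\delta_N(e)\le2\Phi(N)\Pr(e\in\mathbf F)=2\rho r\Pr(e\in\mathbf F).$$
This proves Claim 1.

**Claim 2.** *Let $e$ be a nonloop, and let $K$ be a flat of rank at most $1+sh$. Then $e$ is spanned by a set of at most $s$ elements that is disjoint from $K$.*

If $K$ contained every member of every $\mathcal A_k^e(N)$, then $\delta_N(e)\le n4^{r(K)}\le\kappa$, contrary to (2). So there are a set $G\not\subseteq K$ and a set $W$ of rank at most $s$ that ties $G+e$. The set $W\cap K$ does not span $G$, so $W\setminus K$ spans $G+e$. A basis of $W\setminus K$ proves Claim 2.

Let $\mathbf F_1,\mathbf F_2,\dots$ be independent copies of $\mathbf F$. For a nonloop $e$, let $\xi_e$ be the least $m$ such that $\mathbf F_1\cup\dots\cup\mathbf F_m$ spans $e$.

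**Claim 3.** *For every nonloop $e$, we have $\mathbb E\,\xi_e\le r/(2n)$.*

By Claim 2, we can successively choose sets $P_1,\dots,P_h$, each of size at most $s$ and each spanning $e$, such that $P_i$ is disjoint from $\operatorname{cl}(\{e\}\cup P_1\cup\dots\cup P_{i-1})$. Each $P_i$ is nonempty. List its elements as $x_{i,1},\dots,x_{i,s}$, with repetitions if necessary. For each fixed $j$, the elements $x_{1,j},\dots,x_{h,j}$ are distinct and form an independent set.

Reveal the flats $\mathbf F_1,\mathbf F_2,\dots$ one at a time. Call an element *seen* once it belongs to a revealed flat. In $s$ consecutive phases we construct sets
$$\{1,\dots,h\}=J_0\supseteq J_1\supseteq\dots\supseteq J_s,\qquad|J_j|=\lambda^{s-j}.$$
Phase $j$ ends as soon as at least $\lambda^{s-j}$ of the elements $x_{i,j}$ with $i\in J_{j-1}$ have been seen. We then let $J_j$ consist of the smallest $\lambda^{s-j}$ such indices $i$.

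At any moment before phase $j$ ends, let $U$ be the set of unseen elements $x_{i,j}$ with $i\in J_{j-1}$. Then $U$ is independent and $|U|\ge\lambda^{s-j+1}/2$. Condition on the flats revealed so far. The next flat contains at most $n$ elements of $U$, and by Claim 1 it contains at least $|U|/(2r)$ of them in expectation. So it meets $U$ with probability at least $\lambda^{s-j+1}/(4rn)$.

At most $\lambda^{s-j}$ such successes are needed to end the phase. Hence the expected length of each phase is at most $4rn/\lambda$. After phase $s$ we have $J_s=\{i\}$ for some $i$, and every element of $P_i$ has been seen. Therefore $\mathbb E\,\xi_e\le4rns/\lambda=r/(2n)$. This proves Claim 3.

Let $B$ be a basis of $N$. By Claim 3, $\mathbb E\sum_{e\in B}\xi_e\le r^2/(2n)$. On the other hand, the union of $m$ of our flats has rank at most $mn$. So in every outcome, the $i$th smallest of the numbers $\xi_e$ with $e\in B$ is at least $i/n$. This gives $\sum_{e\in B}\xi_e\ge r(r+1)/(2n)$, a contradiction. ∎

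Call $x$ a *partner* of $e$ in $M$ if $\{e,x\}$ has rank 2 and is $(n+1)$-tied. Let $\nu_M(e)$ be the rank of the set of partners of $e$.

**Corollary 3.3.**

(a) *If $r(M)>0$, then $E(M)$ is the union of at most $\kappa\,r(M)$ flats of rank at most $n$.*

(b) *For every independent set $I$, we have $\sum_{e\in I}\nu_M(e)\le\kappa\,r(M)$.*

*Proof.* For (a), take an optimal cover of $\mathcal A_1(M)$. It covers every nonloop, and each of its flats contains all loops. It has at most $\Phi(M)$ members, and they have rank at most $n$ by Lemma 2.3.

For (b), let $\mathcal F$ be an optimal cover of $\mathcal A_2(M)$. Since $s_2\ge n+1$, every partner of $e$ lies in a member of $\mathcal F$ that contains $e$. Hence
$$\sum_{e\in I}\nu_M(e)\le\sum_{F\in\mathcal F}|F\cap I|\,r(F)\le\sum_{F\in\mathcal F}r(F)^2\le\Phi(M).\qquad∎$$

**Proof of Theorem C.** Since $U_{a+1,b}$ is a minor of $U_{b,2b}$, (F1) gives an $n=n(b,t)\ge2$ with $\omega(M)\le n$. Apply (F2) to each flat of rank greater than $a$ in Corollary 3.3(a). This gives $\tau_a(M)\le\kappa\binom{b-1}{a}^n r(M)$. ∎

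## 4. Short circuits

The first lemma produces partners.

**Lemma 4.1.** *Let $e$ be a nonloop of $N$, and let $T\subseteq E(N)-e$ span $e$. Suppose that, in $N/e$, the set $T$ is not the union of three subsets of smaller rank than $T$. Then $T+e$ ties $\{e,x\}$ in $N$ for some $x\in T$.*

*Proof.* Closures are taken in $N$. If $T+e$ ties itself, then any $x\in T$ works. Otherwise there is a partition $(P_0,Q_0)$ of $T$ such that neither $P_0+e$ nor $Q_0$ spans $T+e$. Since $T$ spans $e$, we can choose $x\in T\setminus\operatorname{cl}(Q_0)$.

Suppose $T+e$ does not tie $\{e,x\}$. Then there is a partition $(P,Q)$ of $T$ such that neither $P+e$ nor $Q$ spans $\{e,x\}$. Thus $x\notin\operatorname{cl}(P+e)$. It follows that $x\in Q$, and hence $e\notin\operatorname{cl}(Q)$.

Let $R=Q_0\cap Q$. We have $T=P_0\cup P\cup R$, and neither $P_0$ nor $P$ spans $T$ in $N/e$. So $R$ does. Therefore $x\in\operatorname{cl}(R+e)\setminus\operatorname{cl}(R)$. By exchange, $e\in\operatorname{cl}(R+x)\subseteq\operatorname{cl}(Q)$, a contradiction. ∎

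The second lemma finds sets to which Lemma 4.1 applies, and which together contain a constant fraction of the nonloops of a given set.

**Lemma 4.2.** *Let $S\subseteq E(N)$, and suppose $\tau_a(N|Z)\le\alpha\,r_N(Z)$ for every $Z\subseteq S$ of positive rank. Let $S^\circ$ be the set of nonloops in $S$, and put $\beta=\alpha a4^a$. Then there are $m\ge0$ and nonempty sets $T_1,\dots,T_m\subseteq S^\circ$ such that:*

(i) *$r(T_i)\le a$, and every subset of $T_i$ of smaller rank than $T_i$ has size at most $|T_i|/4$;*

(ii) *$T_i$ is disjoint from $\operatorname{cl}(T_1\cup\dots\cup T_{i-1})$;*

(iii) *$\sum_i|T_i|\ge|S^\circ|/\beta$.*

*Proof.* Having chosen $T_1,\dots,T_{i-1}$, let $Z_i=S\setminus\operatorname{cl}(T_1\cup\dots\cup T_{i-1})$. In particular, $Z_1=S^\circ$. If $Z_i$ is empty, stop and put $m=i-1$. Otherwise choose a nonempty $T_i\subseteq Z_i$ of rank at most $a$ that maximizes
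$$\sigma_i=|T_i|\,4^{-r(T_i)}.$$
Then (i) and (ii) hold, $\sigma_1\ge\dots\ge\sigma_m$, and $\sigma_i\le|T_i|/4$. Put $Z_i=\emptyset$ for all $i>m$.

Let $j\le m$ be a power of 2, including $j=1$. The set $Z_j\setminus Z_{2j}$ is spanned by fewer than $2j$ of the sets $T_i$, so it has rank at most $2aj$. It is therefore a union of at most $2\alpha aj$ sets of rank at most $a$. By the choice of $T_j$, each of these has size at most $4^a\sigma_j$. Hence
$$|Z_j\setminus Z_{2j}|\le2\beta j\sigma_j\le4\beta\sum_{j/2<i\le j}\sigma_i.$$
Summing over these $j$ gives $|S^\circ|\le4\beta\sum_i\sigma_i\le\beta\sum_i|T_i|$. ∎

**Proof of Theorem B.** By (F1), there is an $n\ge\max(a,2)$, depending only on $a,b,t$, with $\omega(M)\le n$. Let $\kappa=\kappa(n)$, let $\alpha$ be given by Theorem C, and put
$$\beta=\alpha a4^a,\qquad L=4\beta\kappa(a+1)^2.$$

Let $r=r(M)$ and $S=E(M)\setminus B$, so $|S|=r^*(M)>0$. Let $d$ be the minimum of $|C\cap B|$ over all circuits $C$ with $|C\setminus B|\le a+1$. Fundamental circuits show that such circuits exist. We prove that
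$$d\,|S|\le4a\beta L\,r,\tag{3}$$
which gives the theorem.

We may assume $d\ge1$, and so $r\ge1$. Then $S$ contains no circuit of size at most $a+1$, so a set of rank at most $a$ contains at most $a$ elements of $S$. By Theorem C, $|S|\le a\alpha r$. This proves (3) when $d\le L$. From now on assume $d>L$.

We define a quantity $f(X,e)$ for $X\subseteq B$ and $e\in B\setminus X$, and estimate its sums in two ways.

**Step 1: an upper bound.** For each $X\subseteq B$, fix a sequence $S=S_1^X\supseteq S_2^X\supseteq\cdots$ in which $S_{j+1}^X$ is obtained from $S_j^X$ by removing a basis of $(M/X)|S_j^X$. Let
$$N_j^X=(M/X)\,|\,\operatorname{cl}_{M/X}(S_j^X).$$
The removed bases are disjoint, so $\sum_j r(N_j^X)\le|S|$. For $e\in B\setminus X$, put
$$f(X,e)=\sum_{j\,:\,e\in E(N_j^X)}\nu_{N_j^X}(e).$$
The set $B\setminus X$ is independent in $M/X$. Applying Corollary 3.3(b) to each $N_j^X$ gives
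$$\sum_{e\in B\setminus X}f(X,e)\le\kappa|S|.\tag{4}$$

**Step 2: a lower bound.** We show that every $Y\subseteq B$ satisfies
$$\sum_{e\in Y}f(Y-e,e)\ge\frac d{(a+1)^2}\left(\frac{|S\setminus\operatorname{cl}_M(Y)|}{\beta}-a\,|B\setminus Y|\right).\tag{5}$$

By Theorem C, Lemma 4.2 applies to $S$ in $M/Y$. Let $T_1,\dots,T_m$ be the resulting sets. By (ii), $m\le r(M/Y)=|B\setminus Y|$.

For each $i$, let $\mathcal D_i$ be a maximal family of disjoint circuits of $M/Y$ contained in $T_i$. Each of these circuits has between $2$ and $a+1$ elements, and at most $a$ elements of $T_i$ are left over. Thus
$$\frac{|T_i|-a}{a+1}\le|\mathcal D_i|\le\frac{|T_i|}2.$$
For each $D\in\mathcal D_i$, choose $Y_D\subseteq Y$ such that $D\cup Y_D$ is a circuit of $M$. By the definition of $d$, we have $|Y_D|\ge d$. For $e\in Y$, let $u_i(e)$ be the number of $D\in\mathcal D_i$ with $e\in Y_D$. Then
$$u_i(e)\le\frac{|T_i|}2,\qquad\sum_{e\in Y}u_i(e)\ge d\,\frac{|T_i|-a}{a+1}.\tag{6}$$

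Fix $e\in Y$ and let $X=Y-e$. For $j\ge1$, call an index $i$ *$j$-good* if $u_i(e)>(a+1)(j-1)$. We claim that if $i$ is $j$-good, then $e\in E(N_j^X)$ and $T_i$ contains a partner of $e$ in $N_j^X$.

The set $T_i+e$ has rank at most $a+1$ in $M/X$. So each basis removed in Step 1 contains at most $a+1$ elements of $T_i$, and
$$|T_i\setminus S_j^X|\le(a+1)(j-1)<u_i(e).$$
This has two consequences.

- The set $S_j^X$ contains some $D\in\mathcal D_i$ with $e\in Y_D$. This $D$ spans $e$ in $M/X$. Hence both $S_j^X$ and $T_i$ span $e$ in $M/X$.
- By (6), $S_j^X$ contains more than half of $T_i$. By (i), it spans $T_i$ in $M/Y=(M/X)/e$.

Together these give $T_i+e\subseteq E(N_j^X)$. The matroids $N_j^X/e$ and $M/Y$ agree on $T_i$, so (i) shows that Lemma 4.1 applies to $T_i$ and $e$ in $N_j^X$. We obtain $x_i\in T_i$ such that $T_i+e$ ties $\{e,x_i\}$. The tying set has rank at most $a+1\le n+1$. The pair $\{e,x_i\}$ has rank 2, because $x_i$ is not a loop of $M/Y$. So $x_i$ is a partner of $e$, as claimed.

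For fixed $j$, the elements $x_i$ obtained from the $j$-good indices are distinct and independent in $M/Y$, by (ii). They are therefore independent in $M/X$. So the term of $f(X,e)$ indexed by $j$ is at least the number of $j$-good indices. Each $i$ is $j$-good for exactly $\lceil u_i(e)/(a+1)\rceil$ values of $j$. Hence
$$f(Y-e,e)\ge\frac1{a+1}\sum_{i=1}^m u_i(e).$$
Summing over $e\in Y$, and using (6), (iii) and $m\le|B\setminus Y|$, gives (5).

**Step 3: averaging.** Let $p=L/d$, so $0<p<1$. Form $\mathbf Y\subseteq B$ by including each element independently with probability $1-p$. For $X\subseteq B$ and $e\in B\setminus X$, we have
$$\Pr(\mathbf Y=X+e)=\frac{1-p}{p}\Pr(\mathbf Y=X).$$
Together with (4), this gives
$$\mathbb E\sum_{e\in\mathbf Y}f(\mathbf Y-e,e)=\frac{1-p}p\,\mathbb E\sum_{e\in B\setminus\mathbf Y}f(\mathbf Y,e)\le\frac{\kappa|S|}p=\frac d{(a+1)^2}\cdot\frac{|S|}{4\beta}.\tag{7}$$

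An element $x\in S$ lies in $\operatorname{cl}_M(\mathbf Y)$ only if $\mathbf Y$ contains all the basis elements of its fundamental circuit. There are at least $d$ of these, so the probability is at most $(1-p)^d\le\exp(-L)\le1/2$. Also $\mathbb E|B\setminus\mathbf Y|=pr$. Taking expectations in (5) and comparing with (7), we obtain
$$\frac{|S|}{2\beta}-apr\le\frac{|S|}{4\beta}.$$
Thus $|S|\le4a\beta pr=4a\beta Lr/d$, which is (3). ∎

## 5. Proofs of Theorems A and D

**Proof of Theorem A.** Each of the four listed matroids is a minor of the corresponding matroid for $t+1$, so we may assume $t\ge2$. Let $M$ be a nonempty cosimple matroid with none of the four minors.

The dual $M^*$ is simple and has no $U_{2,t+2}$- or $M(K_t)$-minor. By (F3), $|E(M)|\le\ell\,r^*(M)$, where $\ell$ depends only on $t$. In particular, $r^*(M)>0$.

Theorem B applies to $M$ with $a=t-1$ and $b=t+2$. By (1),
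$$\operatorname{girth}(M)\le c\,\frac{|E(M)|}{r^*(M)}\le c\ell.$$
Any integer $g(t)>c\ell$ works. ∎

**Proof of Theorem D.** Let $c$ and $\alpha$ be the constants of Theorems B and C for $a=t-1$ and $b=2t$. Choose an integer $k>c\alpha t^2$. Let $M$ satisfy the hypothesis of the first assertion.

By Theorem C, we can partition $E(M)$ into sets $E_1,\dots,E_m$, each of rank less than $t$, with $m\le\alpha\,r(M)$. Choose a basis $I_i$ of each $E_i$, and let $Z=I_1\cup\dots\cup I_m$. Then $Z$ spans $M$ and $|Z|\le\alpha t\,r(M)$.

The matroid $(M|Z)^*$ is a minor of $M^*$, and its corank is $r(M)>0$. By (1), it has a circuit $D$ with
$$|D|\le c\,|Z|/r(M)\le c\alpha t.$$
This $D$ is a cocircuit of $M|Z$, so $H=\operatorname{cl}_M(Z\setminus D)$ is a hyperplane of $M$. It contains every $E_i$ with $I_i\cap D=\emptyset$. Since the $I_i$ are disjoint, the cocircuit $C^*=E(M)\setminus H$ lies in the union of at most $|D|$ of the sets $E_i$. Hence $r(C^*)\le c\alpha t^2<k$. This proves the first assertion.

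If also $r(M)\ge k$, then neither $C^*$ nor $H$ is spanning, and
$$r(C^*)+r(H)-r(M)=r(C^*)-1<k-1.$$
So $M$ is not vertically $k$-connected. This proves the second assertion. ∎

**Remark.** Theorem C settles only the linear case of the Growth Rate Conjecture. The exponential case is treated in [5, 11], and we make no claim about the quadratic case.
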